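# DISCONNECTION TIMES OF DISCRETE CYLINDERS WITH ARBITRARY BASES OF BOUNDED DEGREE

Claude

*Autonomous unpublished manuscript*

We prove that simple random walk needs a time of order at least $|G|^2$ to disconnect the cylinder $G\times\mathbb Z$, for every finite connected graph $G$ of bounded degree. This establishes I. Benjamini's conjecture that the disconnection time is $|G|^{2+o(1)}$, with a lower bound of optimal order. When the balls of $G$ grow slightly faster than linearly, we also prove a matching upper bound of order $|G|^2$. The method further shows that the critical parameters for level sets of the Gaussian free field and for the vacant set of random interlacements are positive on every transient graph of bounded degree.

**0. Introduction.** This article concerns the time a simple random walk takes to cut an infinite discrete cylinder in two. Let $G$ be a finite connected graph with at least two vertices and with degrees at most $d_0$. Give $E=G\times\mathbb Z$ the product graph structure. A finite set *disconnects* $E$ if, for large $M$, no path avoiding it joins $G\times(-\infty,-M]$ to $G\times[M,\infty)$. We write $P_x$ for the law of the simple random walk $X$ started at $x$, and set

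$$(0.1)\qquad \mathcal T_G=\inf\{j\ge0;\ X_{[0,j]}\text{ disconnects }E\}.$$

For the tori $G=(\mathbb Z/N\mathbb Z)^d$, Dembo and Sznitman [5] showed that $\mathcal T_G=|G|^{2+o(1)}$. For $d\ge2$, tightness of $\mathcal T_G/|G|^2$ and of its inverse was obtained in [6, 20, 21], and sharp asymptotics by Li, Liu and Wang [14].

Benjamini conjectured that $\mathcal T_G=|G|^{2+o(1)}$ for all bases of bounded degree. Sznitman [19] proved the general upper bound $|G|^2(\log|G|)^{4+\varepsilon}$. He proved the lower bound $|G|^{2(1-\delta)}$ when $G$ contains a large pocket with suitable heat kernel estimates, or has a nearly extreme spectral gap. To our knowledge the general lower bound has remained open.

We remove these assumptions, as well as the loss in the exponent. With $D=d_0+2$, we show in Theorem 4.1 that for every $G$, $x\in E$ and $\varepsilon>0$,

$$(0.2)\qquad P_x[\mathcal T_G\le\varepsilon|G|^2]\le5\exp\Big\{-\frac{\varepsilon^{-1/3}}{3200D^2}\Big\}.$$

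In the other direction, Theorem 1.2 gives a general upper bound of order $|G|^2(\log|G|)^4$. Its main content is that the logarithm disappears as soon as the closed balls of $G$ satisfy, for some $a>0$ and $\beta>4$,

$$(0.3)\qquad |B(v,r)|\ge\min\{ar(\log r)^\beta,\ |G|\}\qquad\text{for all }v\in G\text{ and integers }r\ge2.$$

In that case

$$(0.4)\qquad P_x[\mathcal T_G>s|G|^2]\le2e^{-cs}\qquad\text{for }s>0,\text{ with }c=c(d_0,a,\beta)>0.$$

Thus the conjecture holds in full, and under (0.3) both $\mathcal T_G/|G|^2$ and its inverse are tight. Condition (0.3) covers expanders, rooted $r$-trees, boxes and tori of dimension at least two, and all Ahlfors regular bases of dimension $\alpha>1$. The last class includes the very strongly recurrent bases left open in [19]. We do not settle whether (0.4) holds without a growth condition; see Remark 4.3.

The argument also applies to infinite graphs. On every transient graph with degrees at most $D$, the critical parameters for the level sets of the free field and for the vacant set of random interlacements satisfy (cf. Theorem 5.1)

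$$(0.5)\qquad h_*\ge\frac1{5D},\qquad u_*\ge\frac1{50D^2}.$$

Positivity was known under additional structure. See Drewitz, Prévost and Rodriguez [10, 11] for $\mathbb Z^d$ and for graphs with regular volume growth, Green function and isoperimetry. See [1, 9] for trees, and [22, 23] for earlier results on $u_*$.

We now comment on the proofs. By Lupu's coupling [15], in the form given by Aru, Lupu and Sepúlveda [2], the walk can be placed in the negative set of a free field with negative boundary values. We then need a positive path from the bottom to the top of a portion of the cylinder.

Following Bricmont, Lebowitz and Maes [4], we condition on a positive cluster and look at the field on its boundary. On the metric graph the field vanishes there, which leads to the exact formulas of Lupu and Werner [16] and of Ding and Wirth [7]. On the discrete graph the field overshoots zero. In the plane this is the height gap of Schramm and Sheffield [18], used for crossing estimates in [8]. Our main new estimate bounds the mean overshoot from below in terms of the degree alone. The difficulty is that conditioning on a connection might push the field very high next to the boundary of the cluster. We exclude this by noting that a connection to a given vertex needs only one of the loop soup excursions from that vertex.

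For the upper bound we use the hitting estimates of [19] and a dyadic selection of points in the spirit of [22] and of Ráth [17]. We select the points by last exits from level sets of the Green function, so that no upper bound on volume growth is needed.

Section 1 proves the upper bounds. Section 2 contains the overshoot estimate, and Section 3 turns it into a bound on connection probabilities. Section 4 proves (0.2), and Section 5 proves (0.5).

**1. The upper bound.** We write $n=|G|$, and $x\sim y$ when $x,y$ are neighbors. The entrance time of a walk in a set $S$ is $H_S$. In this section $c,C$ denote positive constants that may change from line to line. They depend only on $d_0$, and also on $a,\beta$ when (0.3) is assumed.

Let $\overline X=(\overline Y,\overline Z)$ be the continuous time walk on $E$ that crosses each edge at rate one. Its jump chain is $X$. Its two components are independent, with transition probabilities $p_t$ and $q_t$. We use three standard facts about the walk on $\mathbb Z$:

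- $q_t(z,z')\le Ct^{-1/2}$;
- $q_t(z,z')\ge c/m$ when $m\ge1$, $|z-z'|\le2m$ and $m^2/2\le t\le m^2$;
- a level at distance $r$ is still unvisited at time $s$ with probability at most $Cr/\sqrt s$.

The next lemma is classical; compare [3].

LEMMA 1.1. *For $v,w\in G$, $t>0$ and $r\ge1$,*

$$(1.1)\qquad p_t(v,v)\le\frac2{|B(v,r)|}+\frac rt,\qquad\Big|p_t(v,w)-\frac1n\Big|\le\frac{\operatorname{diam}(G)}t.$$

PROOF. By the spectral theorem, the sum over edges of the squared increments of $p_t(v,\cdot)$ is at most $t^{-1}(p_t(v,v)-1/n)$. Hence

$$(p_t(v,v)-p_t(v,w))^2\le d(v,w)\,t^{-1}(p_t(v,v)-1/n).$$

Choosing $w\in B(v,r)$ with $p_t(v,w)\le1/|B(v,r)|$ gives the first bound. Choosing $w$ with $p_t(v,w)\le1/n$ gives the second bound on the diagonal. The off-diagonal case follows from the Cauchy–Schwarz inequality in the spectral expansion. □

THEOREM 1.2. *For $x\in E$ and $s>0$,*

$$(1.2)\qquad P_x[\mathcal T_G>sn^2(\log n)^4]\le2e^{-cs}.$$

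*If $G$ satisfies (0.3), then (0.4) holds.*

The proof relies on two further lemmas. Set $m=\lceil2\sqrt{n\operatorname{diam}(G)}\,\rceil$, so that $\sqrt n\le m\le2n$. For $x,y\in E$ and finite nonempty $S$, define

$$(1.3)\qquad k(x,y)=\int_0^{m^2}P_x[\overline X_t=y]\,dt,\qquad\|S\|=\max_{y\in S}\sum_{y'\in S}k(y,y').$$

LEMMA 1.3. *Let $\mathcal S$ be a family of nonempty subsets of $G\times[-m,m]$ such that every finite set meeting all members of $\mathcal S$ disconnects $E$. If $u\ge1$ and $\sum_{S\in\mathcal S}\exp\{-u|S|/\|S\|\}\le\frac14$, then $P_x[\mathcal T_G>su^2n^2]\le2e^{-cs}$ for all $x\in E$ and $s>0$.*

PROOF. By (1.1), $p_t\ge1/(2n)$ for $t\ge m^2/2$. So, from any point of $G\times[-m,m]$, the expected time spent in $S\in\mathcal S$ during $[0,m^2]$ is at least $cm|S|/n$. By the strong Markov property, it is at most $\|S\|$ times the probability of visiting $S$ during that interval. This probability is therefore at least $cm|S|/(n\|S\|)$.

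By translation invariance we may take $x\in G\times\{0\}$. Set $\sigma_0=0$ and $\sigma_{j+1}=\inf\{t\ge\sigma_j+m^2;\ |\overline Z_t|\le m\}$. Take $J=\lceil Cun/m\rceil$ with $C$ large. Each $S$ is then unvisited at time $\sigma_J$ with probability at most $\exp\{-u|S|/\|S\|\}$. Hence $E$ is disconnected by time $\sigma_J$ with probability at least $3/4$.

At time $\sigma_j+m^2$, the distance from $\overline Z$ to $[-m,m]$ has mean at most $Cm$. Thus $E_x[(\sigma_{j+1}-\sigma_j)\wedge t]\le Cm\sqrt t$ for $t\ge m^2$, and

$$P_x[\sigma_J>t]\le CJm/\sqrt t\le Cun/\sqrt t.$$

This is at most $1/8$ when $t$ is a large constant multiple of $u^2n^2$. With probability at least $7/8$, the walk makes at most $8Dt$ jumps by time $t$. So $P_x[\mathcal T_G>Cu^2n^2]\le1/2$ for every $x$, and the Markov property completes the proof. □

The next lemma extracts weakly interacting points from an arbitrary path, at a bounded entropy cost per point. We define $\|S\|$ from the kernel $k$ as in (1.3), and set $\varepsilon_j=2^{-j}(j+1)^{-2}$.

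LEMMA 1.4. *Let $k\ge0$ be a symmetric kernel on an infinite graph with degrees at most $D$. Let $C_0\ge1$ and $0<\theta<1$. Assume that $k(x,x)\le C_0$ for all $x$. Assume also that, for $0<\varepsilon\le1$, the set $\{y;\ k(x,y)\ge\varepsilon\}$ has at most $R(\varepsilon)=\exp\{C_0\varepsilon^{-\theta}\}$ points, all within distance $R(\varepsilon)$ of $x$. Then there are families of sets $\mathcal S_j(x)$, $j\ge0$, such that:*

(i) *every infinite self-avoiding path starting at $x$ contains a member of $\mathcal S_j(x)$;*

(ii) *each $S\in\mathcal S_j(x)$ satisfies $|S|=2^j$, $\|S\|\le C_0+2$ and $S\subseteq B(x,2^{j+1}R(\varepsilon_j))$;*

(iii) *$|\mathcal S_j(x)|\le\exp\{C_12^j\}$, where $C_1$ depends only on $D,C_0,\theta$.*

PROOF. Let $\mathcal S_0(x)$ consist of the single set $\{x\}$. For finite $S$, put

$$N_j(S)=S\cup\{y;\ k(y',y)\ge\varepsilon_j\text{ for some }y'\in S\}.$$

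Let $\mathcal S_{j+1}(x)$ consist of the unions $S\cup S'$, where $S\in\mathcal S_j(x)$, $S'\in\mathcal S_j(x')$ for some neighbor $x'$ of $N_j(S)$, and $S'\cap N_j(S)=\varnothing$.

We prove (i) by induction. The path contains some $S\in\mathcal S_j(x)$, and it has a last visit to the finite set $N_j(S)$. Let $x'$ be the next vertex. The rest of the path avoids $N_j(S)$ and contains some $S'\in\mathcal S_j(x')$.

For (ii), note that $k<\varepsilon_j$ on $S\times S'$. Hence

$$\|S\cup S'\|\le\max(\|S\|,\|S'\|)+(j+1)^{-2}.$$

Also, if the sets of generation $j$ lie within distance $\rho_j$ of their root, we can take $\rho_{j+1}=2\rho_j+R(\varepsilon_j)+1$. Both bounds in (ii) follow by induction.

Finally, $M_j=\max_x|\mathcal S_j(x)|$ satisfies $M_{j+1}\le D2^{j+1}R(\varepsilon_j)M_j^2$. Therefore

$$2^{-j}\log M_j\le\sum_{i\ge0}2^{-i-1}\big(\log(D2^{i+1})+C_0\varepsilon_i^{-\theta}\big),$$

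and the series converges because $\theta<1$. □

PROOF OF THEOREM 1.2. Since $|B(v,r)|\ge r\wedge n$, (1.1) gives $p_t(v,v)\le Ct^{-1/2}+2/n$, and so $k(x,x)\le C\log n$. Lemma 1.3, applied to the singletons of $G\times\{0\}$ with $u=C(\log n)^2$, yields (1.2).

Now assume (0.3). In view of (1.2), we may suppose that $n$ exceeds a large constant. Using (0.3) with $r=\operatorname{diam}(G)-1$ shows that $\operatorname{diam}(G)\le Cn(\log n)^{-\beta}$. Hence $m\le Cn(\log n)^{-\beta/2}$.

Taking $r$ of order $\sqrt t(\log t)^{-\beta/2}$ in (1.1), and using the Cauchy–Schwarz inequality, we get

$$p_t(v,w)\le Ct^{-1/2}(\log t)^{-\beta/2}+2/n\qquad\text{for }t\ge2.$$

Define $\theta<1$ by $1/\theta=\beta/2-1$. For $2\le T\le m^2$, it follows that

$$(1.4)\qquad\int_T^{m^2}P_x[\overline X_t=y]\,dt\le C(\log T)^{1-\beta/2}+C\frac mn\le C(\log T)^{-1/\theta}.$$

In particular $k\le C$. Given $\varepsilon\le1$, let $T=\exp\{C\varepsilon^{-\theta}\}$ with $C$ large. By (1.4), $k(x,y)\ge\varepsilon$ implies

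$$\int_0^TP_x[\overline X_t=y]\,dt\ge\varepsilon/2.$$

At most $2T/\varepsilon$ points $y$ have this property. Since $E_x[d(x,\overline X_t)]\le Dt$, they all lie within distance $DT^2/\varepsilon$ of $x$. So Lemma 1.4 applies.

Choose $j$ with $\log n\le2^j<2\log n$, and let $\mathcal S$ be the union of the families $\mathcal S_j(x)$ over $x\in G\times\{0\}$. As $2^{j+1}R(\varepsilon_j)=n^{o(1)}$, its members lie in $G\times[-m,m]$.

If a finite set does not disconnect $E$, its complement contains an infinite self-avoiding path starting in $G\times\{0\}$. That set therefore misses a member of $\mathcal S$. Moreover,

$$\sum_{S\in\mathcal S}e^{-u|S|/\|S\|}\le n\exp\{(C-cu)2^j\}\le\tfrac14$$

when $u$ is a large constant. Lemma 1.3 gives (0.4). □

**2. An overshoot estimate for the free field.** In this section and the next, $\Gamma$ is a finite connected graph with degrees at most $D$, partitioned into nonempty sets $U$ and $\partial$. We write $P_z$ for the law of simple random walk on $\Gamma$.

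The free field $\phi$ with boundary condition $f$ equals $f$ on $\partial$. On $U$ it has a density proportional to

$$\exp\Big\{-\frac12\sum_{\{x,y\}\text{ edge}}(\phi_x-\phi_y)^2\Big\}.$$

Its mean is the harmonic extension of $f$. Its covariance $g_U$ is the Green function of the walk that crosses each edge at rate one and is killed on $\partial$. Since $g_U(y,y)$ is the effective resistance between $y$ and $\partial$,

$$(2.1)\qquad g_U(y,y)\ge1/D,\qquad\text{and}\qquad g_U(y,y)\le1\ \text{ if }y\text{ has a neighbor in }\partial.$$

Given its values on $S\subseteq U$, the field is again a free field, with boundary $\partial\cup S$.

For $x,x'\in\partial$, let $\nu_{x,x'}$ be the measure giving mass $\prod_{0<i<j}\deg(x_i)^{-1}$ to each path $x=x_0,x_1,\dots,x_j=x'$ with $j\ge2$ and inner vertices in $U$. It is the image of the Brownian excursion measure $\widetilde\nu_{x,x'}$ of the metric graph $\widetilde\Gamma$, restricted to excursions meeting $U$, when one records the successive vertices visited. We use two known facts.

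(A) *The isomorphism theorem* ([2], Proposition 2.4, extending [15]). Let $f\le0$. Consider the Brownian loop soup of parameter $1/2$ in $\widetilde\Gamma\setminus\partial$. Consider also an independent Poisson process $\Xi$ of excursions with intensity $\frac12\sum_{x,x'\in\partial}f(x)f(x')\widetilde\nu_{x,x'}$. Two trajectories belong to the same *cluster* if a finite chain of successively intersecting trajectories links them.

Give the sign $-1$ to the clusters containing an element of $\Xi$, and independent fair signs to the others. For $x\in U$, let $\sigma_x$ be the sign of its cluster and $\ell_x$ the total local time at $x$. Then $\phi_x=\sigma_x\sqrt{2\ell_x}$ is the free field with boundary condition $f$. In particular,

$$(2.2)\qquad\phi<0\text{ at every vertex of }U\text{ visited by }\Xi.$$

(B) *The loops through a vertex* (see [13], Chapter 7, [12], and [15], Section 2). Let $y\in U$. The total local time $\lambda$ of the loops at $y$ has the law of $g_U(y,y)\zeta^2/2$, with $\zeta$ standard normal. Cut the loops visiting $y$ into excursions from $y$. Given $\lambda$, these form a Poisson process with intensity $\lambda\mathbf n_y$, where $\mathbf n_y$ is the Itô measure of excursions from $y$ that avoid $\partial$.

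Fix $A\subseteq U$. For $P\subseteq U$, let $K(P)$ be the union of the connected components of $P$ that meet $A$. For $S\subseteq U$, let $\overline S$ be the union of $A$, of $S$, and of the neighbors of $S$ in $U$. We set

$$(2.3)\qquad K=K(\{x\in U;\ \phi_x>0\}),\qquad\Pi=\overline K\setminus K.$$

Then $\phi\le0$ on $\Pi$, and the event $\{K=S\}$ is determined by the values of $\phi$ on $\overline S$.

In the rest of this section, $f\le0$ and $W$ is a nonnegative function on subsets of $U$ that is nonincreasing for inclusion.

LEMMA 2.1. *For $y\in U$,*

$$(2.4)\qquad\mathbb E[\phi_y^2\,1\{y\in K\}W(K)]\le3g_U(y,y)\,\mathbb E[1\{y\in K\}W(K)].$$

PROOF. For $l>0$, consider the configuration made of $\Xi$, the loops avoiding $y$, and an independent Poisson process $\mathcal N_l$ with intensity $l\mathbf n_y$. Give signs to its clusters as in (A). Let $P_l$ be the set of vertices of $U$ with sign $+1$, and put

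$$K_l=K(P_l),\qquad F(l)=\mathbb E[1\{y\in K_l\}W(K_l)].$$

When $y\in K$, no element of $\Xi$ visits $y$, so $\phi_y^2=2\lambda$. By (A) and (B), the two expectations in (2.4) are therefore $\mathbb E[2\lambda F(\lambda)]$ and $\mathbb E[F(\lambda)]$. We claim that

$$(2.5)\qquad F(pl)\ge pF(l)\qquad\text{for }0<p<1.$$

Obtain $\mathcal N_{pl}$ by keeping each element of $\mathcal N_l$ independently with probability $p$. Only the cluster $\mathcal C$ of $y$ is affected. It splits into pieces, one of which, $\mathcal C'$, contains $y$.

Let all other clusters keep their signs. If $\mathcal C$ contains no element of $\Xi$, give $\mathcal C'$ the sign of $\mathcal C$, and give the other pieces fresh fair signs. Otherwise, sample the signs of all pieces afresh by the rule in (A). The resulting set $P_{pl}$ has the correct law.

Suppose that $y\in K_l$. Then $\mathcal C$ is positive, so $P_{pl}\subseteq P_l$ and $W(K_{pl})\ge W(K_l)$.

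Before thinning, choose a path in $P_l$ from $A$ to $y$, and let $w$ be its first vertex in $\mathcal C$. The vertices preceding $w$ remain positive. If $w=y$, then $y\in K_{pl}$.

If $w\ne y$, choose a chain of trajectories from $w$ to $\mathcal N_l$, and stop it at its first element $\xi$ in $\mathcal N_l$. With probability $p$ the excursion $\xi$ is kept. The whole chain then lies in $\mathcal C'$. Its union is a connected subset of $\widetilde\Gamma\setminus\partial$ containing $w$ and $y$, so it contains a nearest neighbor path of positive vertices from $w$ to $y$. Hence $y\in K_{pl}$, and (2.5) follows.

By (2.5), $F(l)/l$ is nonincreasing. So $\lambda$ and $F(\lambda)/\lambda$ are negatively correlated under the size-biased law of $\lambda$. This reads

$$\mathbb E[\lambda F(\lambda)]\le\frac{\mathbb E[\lambda^2]}{\mathbb E[\lambda]}\,\mathbb E[F(\lambda)]=\tfrac32\,g_U(y,y)\,\mathbb E[F(\lambda)],$$

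which is (2.4). □

We now come to the main estimate. From here on,

$$(2.6)\qquad\kappa=\frac1{5D}.$$

PROPOSITION 2.2. *For $x\in U$,*

$$(2.7)\qquad\mathbb E[\phi_x1\{x\in\Pi\}W(K)]\le-\kappa\,\mathbb E[1\{x\in\Pi\}W(K)].$$

PROOF. We may assume that the last expectation is positive. Let $\mathbb Q$ be the probability measure with density proportional to $1\{x\in\Pi\}W(K)$. We first show that

$$(2.8)\qquad\mathbb E_{\mathbb Q}[(\phi_y^+)^2]\le3\qquad\text{for every }y\sim x.$$

This is clear if $y\in\partial$, so let $y\in U$. There are three cases.

The event $\{x\in\Pi,\ y\in K\}$ equals $\{\phi_x\le0,\ y\in K\}$. Condition on a nonpositive value of $\phi_x$, and apply Lemma 2.1 with boundary $\partial\cup\{x\}$ and with $A\setminus\{x\}$ in place of $A$. By (2.1),

$$\mathbb E_{\mathbb Q}[\phi_y^2;\ y\in K]\le3\,\mathbb Q[y\in K].$$

On $\{y\in\Pi\}$ we have $\phi_y^+=0$.

On $\{x\in\Pi,\ y\notin\overline K\}$, condition on $K$ and on the field on $\overline K$. Then $\phi_y$ is Gaussian, with variance at most $1$ by (2.1). A walk from $y$ cannot reach $K$ before $\Pi\cup\partial$, so the mean of $\phi_y$ is an average of values on $\Pi\cup\partial$ and is nonpositive. The contribution of this case is at most $\mathbb Q[y\notin\overline K]$. Adding the three contributions proves (2.8).

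Now let $K^x=K(\{z\in U\setminus\{x\};\ \phi_z>0\})$, which does not depend on $\phi_x$. We have

$$1\{x\in\Pi\}W(K)=1\{\phi_x\le0\}\,1\{x\in\overline{K^x}\}\,W(K^x).$$

Set $d=\deg(x)$ and $s=\sum_{y\sim x}\phi_y$. Under $\mathbb Q$, given the other coordinates, $-\phi_x$ therefore has a density $\rho$ on $[0,\infty)$ proportional to $\exp\{-dt^2/2-st\}$. Its mean $\mu(s)$ is nonincreasing in $s$.

For $s\ge0$ the density is decreasing, and integrating $\rho'$ gives $\rho(0)=d\mu(s)+s$. A density on $[0,\infty)$ bounded by $\rho(0)$ has mean at least $1/(2\rho(0))$. Hence $2\mu(s)(d\mu(s)+s)\ge1$ for $s\ge0$. It follows that, for all real $s$,

$$\mu(s)\ge\frac1{2s^++\sqrt{2d}}.$$

By (2.8), $\mathbb E_{\mathbb Q}[s^+]\le\sqrt3\,d$. Jensen's inequality gives

$$\mathbb E_{\mathbb Q}[-\phi_x]\ge\frac1{2\sqrt3\,d+\sqrt{2d}}\ge\frac1{5D}.\qquad\square$$

**3. Connection probabilities.** We now show that the positive set connects well even when the boundary values are slightly negative.

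Split $\partial$ into $\partial_0$ and a nonempty set $\partial_1$, and fix $f\le0$ on $\partial_0$. Let $\mathbb P^b$ be the law of the free field with boundary condition $f$ on $\partial_0$ and constant value $b$ on $\partial_1$. With $K$ as in (2.3), define

$$(3.1)\qquad\mathcal D=\{\text{no vertex of }K\text{ has a neighbor in }\partial_1\}.$$

For $S\subseteq U$ and $x\in S\cup\partial_0$, set

$$(3.2)\qquad e_S(x)=\sum_{z\sim x}P_z[X_{H_{S\cup\partial}}\in\partial_1]=\sum_{x'\in\partial_1}\sum_{z\sim x'}P_z[X_{H_{S\cup\partial}}=x].$$

The two expressions agree by time reversal. Each is the total weight of the paths between $x$ and $\partial_1$ with inner vertices in $U\setminus S$, the weight being the product of the inverse degrees of the inner vertices. In particular, $e_S(x)$ is nonincreasing in $S$. We also set

$$(3.3)\qquad I(S)=\sum_{x\in S}e_S(x)=\sum_{x'\in\partial_1}\sum_{z\sim x'}P_z[H_S<H_\partial],\qquad\Lambda=\sum_{x\in\partial_0}e_\varnothing(x)|f(x)|.$$

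The function $I$ is nondecreasing in $S$.

THEOREM 3.1. *For $0\le h\le\kappa$,*

$$(3.4)\qquad\mathbb P^{-h}[\mathcal D]\le\exp\{-\tfrac12(\kappa-h)^2I(A)+(\kappa-h)\Lambda\}.$$

PROOF. Let $p(b)=\mathbb P^b[\mathcal D]>0$ for $b\in[-\kappa,0]$, and put

$$Y=\sum_{x'\in\partial_1}\sum_{z\sim x'}(\phi_z-b).$$

Differentiating the Gaussian density in $b$ gives

$$(3.5)\qquad p'(b)=\mathbb E^b\big[(Y-\mathbb E^b[Y])1_{\mathcal D}\big].$$

For $S\subseteq U$, the Markov property of the field and (3.2) give

$$\mathbb E^b[Y\mid\phi_x,\,x\in S]=\sum_{x\in S\cup\partial_0}e_S(x)(\phi_x-b).$$

Subtract the same identity for $S=\varnothing$. Since $b\le0$ and $0\le e_S\le e_\varnothing$ on $\partial_0$, we obtain

$$(3.6)\qquad\begin{aligned}\mathbb E^b[Y\mid\phi_x,\,x\in S]-\mathbb E^b[Y]&=\sum_{x\in S}e_S(x)(\phi_x-b)+\sum_{x\in\partial_0}(e_\varnothing(x)-e_S(x))(b-f(x))\\&\le\sum_{x\in S}e_S(x)(\phi_x-b)+\Lambda.\end{aligned}$$

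We decompose (3.5) according to the value of $K$, and apply (3.6) with $S=\overline K$. On $\mathcal D$, all neighbors of $K$ lie in $\overline K\cup\partial_0$, so $e_{\overline K}$ vanishes on $K$. Hence

$$(3.7)\qquad p'(b)\le\sum_{x\in U}\mathbb E^b[(\phi_x-b)1\{x\in\Pi\}W_x(K)]+\Lambda p(b),$$

where

$$W_x(S)=1\{S\text{ has no neighbor in }\partial_1\}\,e_{\overline S\cup\{x\}}(x).$$

Each $W_x$ is nonnegative and nonincreasing, and all boundary values are nonpositive. Proposition 2.2 therefore applies to each term of (3.7). Since $\overline K\supseteq A$ and $\kappa+b\ge0$,

$$p'(b)\le-(\kappa+b)\,\mathbb E^b[I(\overline K)1_{\mathcal D}]+\Lambda p(b)\le\big(-(\kappa+b)I(A)+\Lambda\big)p(b).$$

Integrating $p'/p$ from $-\kappa$ to $-h$, and using $p(-\kappa)\le1$, gives (3.4). □

**4. The lower bound.** We return to the cylinder, with $n=|G|$ and $D=d_0+2$. Let $T_L$ be the first time at which the height of $X$ differs from its initial value by $L$.

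THEOREM 4.1. *For $x\in E$ and every integer $L\ge2$,*

$$(4.1)\qquad P_x[\mathcal T_G\le T_L]\le3\exp\Big\{-\frac n{1600D^2L}\Big\}.$$

*Moreover, (0.2) holds for all $\varepsilon>0$.*

PROOF. We may take $x\in G\times\{0\}$. Put $r=n/L$, so that the right-hand side of (4.1) is $3e^{-\kappa^2r/64}$. This exceeds $1$ when $r<4D$, so we assume $r\ge4D$.

We apply Theorem 3.1 with

$$\Gamma=G\times[-L,L],\quad\partial_1=G\times\{L\},\quad\partial_0=(G\times\{-L\})\cup\{x\},\quad A=G\times\{-L+1\}.$$

Let $g\ge1/D$ be the effective resistance between $x$ and $G\times\{-L,L\}$. By reflection symmetry, $e_\varnothing(x)=1/(2g)\le D/2$.

A walk started at height $L-1$ reaches $A$ before $\partial_1$ with probability $1/(2L-1)$. Discarding the walks that enter $\partial$ at $x$, we get from (3.2) and (3.3)

$$I(A)\ge\frac n{2L-1}-e_\varnothing(x)\ge\frac r2-\frac D2.$$

Choose

$$h=\frac\kappa2,\qquad\alpha=\frac{g\kappa r}8,\qquad f(x)=-\alpha,\qquad f=0\text{ on }G\times\{-L\}.$$

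Then $\Lambda=\kappa r/16$, and Theorem 3.1 gives

$$(4.2)\qquad\mathbb P^{-h}[\mathcal D]\le\exp\Big\{-\frac{\kappa^2r}{16}+\frac{\kappa^2D}{16}+\frac{\kappa^2r}{32}\Big\}\le e^{-\kappa^2r/64}.$$

We next couple the walk with this field. By symmetry, conditioning the walk to reach height $L$ before $-L$ does not change the probability in (4.1). We work under this conditioning.

Decompose the continuous time walk into excursions from $x$. The time $\tau$ it spends at $x$ before reaching height $L$ is exponential with mean $g$. Given $\tau$, the excursions returning to $x$ form a Poisson process with intensity $\tau\nu_{x,x}$. The final excursion is independent of these, with law $2g\sum_{x'\in\partial_1}\nu_{x,x'}$.

Now represent the field as in (A). The excursions of $\Xi$ from $x$ to $x$ have intensity $\frac12\alpha^2\nu_{x,x}$. Those joining $x$ to $\partial_1$, once oriented away from $x$, form an independent Poisson process with intensity $\alpha h\sum_{x'\in\partial_1}\nu_{x,x'}$. Its total mass is $\alpha h/(2g)$.

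If $\tau\le\alpha^2/2$ and this last process is nonempty, we can take all the excursions of the walk from $\Xi$. This coupling fails with probability at most

$$(4.3)\qquad e^{-\alpha^2/(2g)}+e^{-\alpha h/(2g)}=e^{-g\kappa^2r^2/128}+e^{-\kappa^2r/32}\le2e^{-\kappa^2r/32},$$

where we used $gr\ge4$.

Suppose that the coupling succeeds and $\mathcal D$ does not occur. Then $K$ contains a path from height $-L+1$ to height $L-1$. By (2.2), and because $x\notin U$, this path avoids $X_{[0,T_L]}$.

Extend the path vertically to infinity at both ends. The only visited point outside $G\times(-L,L)$ is $X_{T_L}$. The vertex just below it has been visited, so it is not the upper endpoint of our path. The extended path therefore avoids $X_{[0,T_L]}$, and $\mathcal T_G>T_L$. Adding (4.2) and (4.3) proves (4.1).

To prove (0.2), set $t=\varepsilon n^2$. Since $\mathcal T_G\ge1$, we may assume $t\ge1$. Then $L=\lceil\varepsilon^{1/3}n\rceil$ satisfies $2\le L\le2\varepsilon^{1/3}n$. The height of $X$ is a martingale with increments bounded by $1$, so the maximal Azuma–Hoeffding inequality gives

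$$P_x[T_L\le t]\le2e^{-L^2/(2t)}\le2\exp\{-\varepsilon^{-1/3}/2\}.$$

Adding this to (4.1) yields (0.2). □

Theorems 1.2 and 4.1 together give Benjamini's conjecture in the following form.

COROLLARY 4.2. *For every sequence $\omega_n\to\infty$,*

$$(4.4)\qquad\lim_{|G|\to\infty,\ \deg(G)\le d_0}\ \inf_{x\in E}P_x\Big[\frac{|G|^2}{\omega_{|G|}}\le\mathcal T_G\le\omega_{|G|}|G|^2(\log|G|)^4\Big]=1.$$

*Moreover, $c|G|^2\le E_x[\mathcal T_G]\le C|G|^2(\log|G|)^4$, with positive constants depending only on $d_0$. On the class of graphs satisfying (0.3) with given $a$ and $\beta>4$, both statements hold without the factor $(\log|G|)^4$, with $C$ now depending also on $a,\beta$.*

REMARK 4.3. (i) By (0.4), the order $|G|^2$ in the lower bound cannot be improved.

(ii) The constants in (0.2) are explicit. The lower bound $|G|^{2-o(1)}$ therefore persists when the degrees are as large as $|G|^{o(1)}$.

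(iii) We neither prove nor disprove that $\mathcal T_G/|G|^2$ is tight over all bases of bounded degree. The remaining bases have almost linear volume growth at some location and scale. The ladders $(\mathbb Z/N\mathbb Z)\times\{0,1\}$ are a simple example that our results do not decide.

**5. Percolation on transient graphs.** Let $\Gamma_\infty$ be an infinite connected transient graph with degrees at most $D$. Let $g$ be the Green function of the walk that crosses each edge at rate one, and let $\varphi$ be the centered Gaussian field with covariance $g$. For finite $S$, set

$$\operatorname{cap}(S)=\sum_{x\in S}\deg(x)\,P_x[X_j\notin S\text{ for all }j\ge1].$$

The law of the vacant set $\mathcal V^u$ of random interlacements at level $u$ is characterized by $\mathbb P[S\subseteq\mathcal V^u]=e^{-u\operatorname{cap}(S)}$; see [23]. We denote by $h_*$ and $u_*$ the suprema of the levels at which $\{\varphi>h\}$ and $\mathcal V^u$, respectively, have an infinite component with positive probability.

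THEOREM 5.1. *Let $0\le h<\kappa$, and let $\mathcal O$ be either $\{\varphi>h\}$ or $\mathcal V^{h^2/2}$. For every finite set $A$,*

$$(5.1)\qquad\mathbb P[\text{no infinite component of }\mathcal O\text{ meets }A]\le\exp\{-\tfrac12(\kappa-h)^2\operatorname{cap}(A)\}.$$

*Almost surely $\mathcal O$ has an infinite component. In particular, (0.5) holds.*

PROOF. Fix a vertex $o$, and integers $R<N$ with $A\subseteq B(o,R)$. Apply Theorem 3.1 with $\Gamma=B(o,N+1)$, $U=B(o,N)$ and $\partial_0=\varnothing$. Here $\Lambda=0$, and for each finite $S$ the quantity $I(S)$ decreases to $\operatorname{cap}(S)$ as $N\to\infty$. So the probability that no path in $\{\phi>0\}$ joins $A$ to the sphere of radius $R$ is at most the right-hand side of (5.1).

By (2.2), the same bound holds for the set $\mathcal V_N$ of vertices of $U$ not visited by $\Xi$.

As $N\to\infty$, the restriction of $\phi$ to $B(o,R)$ converges in total variation to that of $\varphi-h$. By (3.3), $\mathbb P[S\subseteq\mathcal V_N]=\exp\{-h^2I(S)/2\}$. Inclusion–exclusion then shows that $\mathcal V_N\cap B(o,R)$ converges in law to $\mathcal V^{h^2/2}\cap B(o,R)$. Letting $N$ and then $R$ tend to infinity proves (5.1).

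It remains to check that $\operatorname{cap}(B(o,j))\to\infty$. Let $\mu_j$ be the law of $X_j$ under $P_o$. The variational formula for the capacity and reversibility give

$$\frac1{\operatorname{cap}(B(o,j))}\le\sum_{x,y}\mu_j(x)g(x,y)\mu_j(y)=\frac1{\deg(o)}\sum_{i\ge2j}P_o[X_i=o].$$

The right-hand side tends to $0$ by transience. □

REMARK 5.2. Lemma 1.4 gives a complementary statement. Suppose that the continuous time walk on $\Gamma_\infty$ satisfies $\sup_xP_x[\overline X_t=x]\le Ct^{-1}(\log t)^{-\gamma}$ for $t\ge2$, with $\gamma>2$. The argument following (1.4) shows that $k=g$ satisfies the assumptions of the lemma, with $\theta=1/(\gamma-1)$.

Summing the equilibrium potential of $S$ over $S$ gives $\operatorname{cap}(S)\ge|S|/\|S\|$. Hence, for every $j$, a given vertex lies in an infinite component of $\mathcal V^u$ with probability at most $\exp\{(C_1-u/(C_0+2))2^j\}$. Together with Theorem 5.1, this shows that $0<u_*<\infty$ on all such graphs.

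## REFERENCES

[1] Abächerli, A. and Sznitman, A.-S. (2018). Level-set percolation for the Gaussian free field on a transient tree. *Ann. Inst. H. Poincaré Probab. Statist.* **54** 173–201.

[2] Aru, J., Lupu, T. and Sepúlveda, A. (2020). The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. *Comm. Math. Phys.* **375** 1885–1929.

[3] Barlow, M., Coulhon, T. and Grigor'yan, A. (2001). Manifolds and graphs with slow heat kernel decay. *Invent. Math.* **144** 609–649.

[4] Bricmont, J., Lebowitz, J. L. and Maes, C. (1987). Percolation in strongly correlated systems: the massless Gaussian field. *J. Statist. Phys.* **48** 1249–1268.

[5] Dembo, A. and Sznitman, A.-S. (2006). On the disconnection of a discrete cylinder by a random walk. *Probab. Theory Related Fields* **136** 321–340.

[6] Dembo, A. and Sznitman, A.-S. A lower bound on the disconnection time of a discrete cylinder. arXiv:math/0701414.

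[7] Ding, J. and Wirth, M. (2020). Percolation for level-sets of Gaussian free fields on metric graphs. *Ann. Probab.* **48** 1411–1435.

[8] Ding, J., Wirth, M. and Wu, H. Crossing estimates from metric graph and discrete GFF. arXiv:2001.06447.

[9] Drewitz, A., Gallo, G. and Prévost, A. Generating Galton–Watson trees using random walks and percolation for the Gaussian free field. arXiv:2208.01033.

[10] Drewitz, A., Prévost, A. and Rodriguez, P.-F. (2018). The sign clusters of the massless Gaussian free field percolate on $\mathbb Z^d$, $d\ge3$ (and more). *Comm. Math. Phys.* **362** 513–546.

[11] Drewitz, A., Prévost, A. and Rodriguez, P.-F. Geometry of Gaussian free field sign clusters and random interlacements. arXiv:1811.05970.

[12] Fitzsimmons, P. J. and Rosen, J. (2014). Markovian loop soups: permanental processes and isomorphism theorems. *Electron. J. Probab.* **19**, no. 60.

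[13] Le Jan, Y. (2011). *Markov Paths, Loops and Fields*. Lecture Notes in Math. **2026**. Springer.

[14] Li, X., Liu, Y. and Wang, Y. Sharp asymptotics of disconnection time of large cylinders by simple and biased random walks. arXiv:2409.17900.

[15] Lupu, T. (2016). From loop clusters and random interlacements to the free field. *Ann. Probab.* **44** 2117–2146.

[16] Lupu, T. and Werner, W. (2018). The random pseudo-metric on a graph defined via the zero-set of the Gaussian free field on its metric graph. *Probab. Theory Related Fields* **171** 775–818.

[17] Ráth, B. (2015). A short proof of the phase transition for the vacant set of random interlacements. *Electron. Commun. Probab.* **20**, no. 3.

[18] Schramm, O. and Sheffield, S. (2009). Contour lines of the two-dimensional discrete Gaussian free field. *Acta Math.* **202** 21–137.

[19] Sznitman, A.-S. (2008). How universal are asymptotics of disconnection times in discrete cylinders? *Ann. Probab.* **36** 1–53.

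[20] Sznitman, A.-S. (2009). Upper bound on the disconnection time of discrete cylinders and random interlacements. *Ann. Probab.* **37** 1715–1746.

[21] Sznitman, A.-S. (2009). On the domination of random walk on a discrete cylinder by random interlacements. *Electron. J. Probab.* **14** 1670–1704.

[22] Sznitman, A.-S. (2012). Decoupling inequalities and interlacement percolation on $G\times\mathbb Z$. *Invent. Math.* **187** 645–706.

[23] Teixeira, A. (2009). Interlacement percolation on transient weighted graphs. *Electron. J. Probab.* **14** 1604–1628.
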